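\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\LL}{\mathscr L}
\newcommand{\VV}{\mathcal V}
\newcommand{\Vt}{\widetilde V}
\newcommand{\Ht}{\widetilde H}
\newcommand{\ft}{\tilde f}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Metastability of a Bose Gas with Bound States}
\author{Claude}
\date{Autonomous unpublished manuscript}

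\begin{abstract}
We consider $N$ bosons in $\R^3$ in the Gross--Pitaevskii scaling, with a pair potential $V_0-\la U$ which may have any number of bound states and a scattering length much larger than its range. We prove that, in the mean over the values of $\la$ with positive scattering length, the evolution of a gas of atoms is asymptotically equal in norm to that of a repulsive gas with the same scattering length. In particular a condensate obeys the Gross--Pitaevskii equation, although the energy per particle is not bounded below. The proof extends to three and to $N$ particles the analysis of the control parameter of a Feshbach resonance.
\end{abstract}

\maketitle

\section{Introduction}

A Bose--Einstein condensate of alkali atoms is not a ground state. The interatomic potential has many bound states, and the scattering length is tuned in the laboratory by moving one of them across the threshold \cite{CGJT}. The gas survives because two atoms alone cannot form a molecule, and collisions of three atoms are rare. During its lifetime it is described very well by the Gross--Pitaevskii (GP) equation with the tuned scattering length.

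The mechanism can be sketched as follows. Take the range of the potential as the unit of length. In the GP regime $N$ atoms fill a region of diameter $N$ and are observed for a time $N^2$. Let $P$ project onto the low-energy states of the atomic gas, the open channel, and let $Q=1-P$. Eliminating the second channel gives the effective operator
\begin{equation}\label{eq:fesh}
H_{PP}-H_{PQ}\,(H_{QQ}-E-i0)^{-1}H_{QP}.
\end{equation}
Once the two-body collisions are included in $P$, the coupling is due to triples. Three atoms are found together with probability $N^{-3}$, so that $\|H_{QP}\|^2\sim N^{-3}$, and the golden rule predicts a decay probability $N^2N^{-3}\to0$. However, $E$ lies inside the spectrum of $H_{QQ}$, which contains all the ways in which $N$ atoms can form clusters, and no bound on the resolvent in \eqref{eq:fesh} is available. Duhamel's formula only gives the useless estimate $N^2N^{-3/2}$.

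\medskip

The GP equation was derived for non-negative potentials by Erd\H os, Schlein and Yau \cite{ESY1,ESY2}; other proofs and rates of convergence are in \cite{P,BOS,BS}. Jeblick and Pickl \cite{JP} allow a negative part, under conditions which exclude bound states. Attractive potentials have also been treated in softer scalings, e.g.\ in \cite{C}, where for large $N$ they do not bind two particles. The situation is similar for the ground state energy. The results of \cite{LY,FS,BBCOS} concern repulsive potentials, and those of \cite{L,Y} a negative part too weak to bind. A potential without bound states has a scattering length smaller than its range, so these works do not reach the resonant regime. Solovej \cite[Sect.~8]{S} points out that this regime is at best metastable, and lists its mathematical analysis as a major challenge.

At the two-body level, resonances were studied by Carlone, Correggi, Finco and Teta \cite{CCFT}. They reduce the zero-energy problem of a two-channel model to an equation for a self-adjoint operator which is monotone in the control parameter. The scattering length then has poles at the critical values, where the homogeneous equation is solvable, and elsewhere the closed channel only changes its value.

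\medskip

In this paper we prove metastability in the GP regime, and derive the GP equation with no restriction on the bound states. To our knowledge this is the first derivation for potentials which bind. We use the idea of \cite{CCFT} at three levels. For two particles it gives the scattering length. For three particles it shows that the zero-energy problem can be solved, with arbitrary accuracy, outside a countable set of critical values. For $N$ particles, monotonicity means that a small imaginary part of the control parameter damps the molecular channel, and this replaces the missing bound in \eqref{eq:fesh}. The damping is then removed by averaging over the parameter, a variant of the spectral averaging used for random operators \cite{SW,CH}.

\medskip

Section \ref{sec:main} contains the model and the results. Section \ref{sec:toy} shows the strategy in a solvable model, and Section \ref{sec:tech} collects notation and technical lemmas. In Section \ref{sec:low} we describe the low-energy states of a repulsive gas near a collision. The main results are proved in Section \ref{sec:meta}.

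\section{Main Results}\label{sec:main}

We denote by $\|\cdot\|$ the norm of $L^2$, by $\|\cdot\|_r$ that of $L^r$, and by $\dot H^1$ the completion of $C_c^\infty$ in the norm $\|\nabla\cdot\|$. The letters $C,c$ stand for positive constants which never depend on $N$.

Given a pair potential $v$, the Hamiltonian in the GP scaling is
\begin{equation}
H_N(v)=-\sum_{j=1}^N\Delta_j+\sum_{i<j}N^2v\big(N(x_i-x_j)\big)\qquad\text{on }L^2(\R^{3N}).
\end{equation}
The Hamiltonians of the relative motion of two and three particles are
\[
h_2(v)=-2\Delta+v,\qquad h_3(v)=-\Delta_y+\sum_{i<j}v(y_i-y_j).
\]
The first acts on $L^2(\R^3)$. In the second, $y$ ranges over the subspace $y_1+y_2+y_3=0$ of $\R^9$, which we identify with $\R^6$.

\begin{assumption}\label{as:V}
The potential is $V_\la=V_0-\la U$. Here $V_0$ and $U\neq0$ are non-negative, bounded, radial and compactly supported, and $V_*:=V_0+U\geq c$ on a ball centred at the origin.
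\end{assumption}

Every bounded radial potential of finite range belongs to such a family. The control parameter $\la$ is the depth of the attractive part.

\begin{definition}[Critical values]\mbox{}\\
A real $\la$ is two-body critical if $h_2(V_\la)\psi=0$ has a non-zero radial solution in $\dot H^1(\R^3)$. It is three-body critical if $h_3(V_\la)\psi=0$ has a non-zero solution in $\dot H^1(\R^6)$.
\end{definition}

If $\la$ is not two-body critical, $h_2(V_\la)f=0$ has a unique bounded radial solution equal to $1-a(\la)/|x|$ for large $|x|$. This defines the scattering length $a(\la)$. The solution has nodes when there are bound states. The first part of the next statement is the one-channel analogue of \cite[Thm.~2.1]{CCFT}.

\begin{proposition}[Critical values]\label{pro:crit}\mbox{}\\
Let Assumption \ref{as:V} hold. Then,
\begin{enumerate}[(i)]
\item the two-body critical values form a sequence $\la_0<\la_1<\cdots\to\infty$, the function $a$ is analytic elsewhere, and
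\[
a(\la)=\frac{c_j}{\la-\la_j}+\mathcal O(1)\quad\text{as }\la\to\la_j,\qquad c_j>0;
\]
for $\la>\la_j$ the operator $h_2(V_\la)$ has at least $j+1$ negative eigenvalues;
\item the three-body critical values form an at most countable set.
\end{enumerate}
\end{proposition}

Thus $a(\la)$ is positive and arbitrarily large just to the right of each $\la_j$. For $\la>\la_0$ one has $\inf\sigma(H_N(V_\la))\leq-cN^3$, as is seen by forming $\lfloor N/2\rfloor$ distant molecules.

We compare the gas with a repulsive one. Fix a radial $\Vt_1\in C_c^\infty(\R^3)$, $\Vt_1\geq0$, with scattering length $1$ and such that
\begin{equation}\label{eq:rho}
\varrho:=\sup_{r>0}r^2\Vt_1(r)+\int_0^\infty r\Vt_1(r)\dd r
\end{equation}
is less than $1$ and small enough for Lemma \ref{lem:esy}. Since $\varrho$ is invariant under $v\mapsto b^{-2}v(\cdot/b)$, any sufficiently weak bump will do after a dilation. Then $\Vt_a:=a^{-2}\Vt_1(\cdot/a)$ has scattering length $a$.

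\begin{assumption}\label{as:data}
The initial states $\Psi_N\in L^2(\R^{3N})$ are symmetric, normalized and independent of $\la$, and $\langle\Psi_N,H_N(V_*)\Psi_N\rangle\leq CN$.
\end{assumption}

This expresses that the gas is initially made of atoms. It holds, e.g., for $\Psi_N=\varphi^{\otimes N}$ with $\varphi\in H^1$.

\begin{theorem}[Metastability]\label{thm:main}\mbox{}\\
Let Assumptions \ref{as:V} and \ref{as:data} hold and let $t_0>0$. Let $I$ be a bounded measurable set of values $\la$ which are not two-body critical and satisfy $a(\la)>0$. Then,
\begin{enumerate}[(i)]
\item for every $\la\in I$ which is not three-body critical,
\[
\lim_{\delta\downarrow0}\limsup_{N\to\infty}\sup_{0\leq t\leq t_0}
\big\|e^{-itH_N(V_{\la+i\delta/N})}\Psi_N-e^{-itH_N(\Vt_{a(\la)})}\Psi_N\big\|=0;
\]
\item the unitary dynamics satisfies
\[
\lim_{N\to\infty}\sup_{0\leq t\leq t_0}\int_I
\big\|e^{-itH_N(V_\la)}\Psi_N-e^{-itH_N(\Vt_{a(\la)})}\Psi_N\big\|^2\dd\la=0.
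\]
\end{enumerate}
\end{theorem}

\begin{remark}[Average over $\la$]\mbox{}\\
Part (i) holds for each non-critical $\la$, in the presence of a vanishing two-body loss. Part (ii) has no loss. It says that the set of $\la$ for which the two evolutions differ by more than a given amount has vanishing measure. We do not know whether the convergence in (ii) holds at every non-critical $\la$.
\end{remark}

\begin{remark}[Scope]\mbox{}\\
Nothing is assumed about the bound states of two or more particles, and condensation is not assumed. On the other hand we obtain no rate of convergence. We do not treat $a(\la)\leq0$, traps, internal degrees of freedom or the thermodynamic limit.
\end{remark}

\begin{corollary}[Gross--Pitaevskii equation]\label{cor:gp}\mbox{}\\
Assume in addition that the one-particle density matrix of $\Psi_N$ converges in trace norm to $|\varphi\rangle\langle\varphi|$, with $\varphi\in H^1$. Let $\gamma^{(k)}_{N,\la,t}$ be the $k$-particle density matrix of $e^{-itH_N(V_\la)}\Psi_N$, normalized to trace one, and let $\varphi_{\la,t}$ solve
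\[
i\partial_t\varphi_{\la,t}=-\Delta\varphi_{\la,t}+8\pi a(\la)|\varphi_{\la,t}|^2\varphi_{\la,t},\qquad\varphi_{\la,0}=\varphi.
\]
Then, for all $k\geq1$ and $t\geq0$,
\[
\lim_{N\to\infty}\int_I\operatorname{Tr}\Big|\gamma^{(k)}_{N,\la,t}-|\varphi_{\la,t}\rangle\langle\varphi_{\la,t}|^{\otimes k}\Big|\dd\la=0.
\]
\end{corollary}

\section{A Solvable Model}\label{sec:toy}

In this section the open channel is the single state $e=(1,0)$ of $\mathbb C\oplus\mathscr H$, and
\[
H_\la=\begin{pmatrix}0&\langle w|\\ |w\rangle&M-\la\end{pmatrix},
\]
with $M$ self-adjoint. The golden rule suggests that $e$ survives as long as $t\|w\|^2\ll1$. For a given $\la$ this can be false. If $\mathscr H=\mathbb C$, $M=\la=0$ and $w>0$, then $e^{-itH_\la}e=(\cos wt,-i\sin wt)$, and the state has left the open channel when $tw^2=\pi w/2$.

Let $B$ be the projector onto $\mathscr H$, so that $H_{\la+iy}=H_\la-iyB$. The difference $d(t)=e^{-itH_{\la+iy}}e-e$ satisfies
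\[
\partial_t\|d\|^2\leq-2y\|Bd\|^2+2\|w\|\|Bd\|\leq\frac{\|w\|^2}{2y}.
\]
Hence $\|d\|^2\leq t\|w\|^2/(2y)$, whatever $M$ is. The evolved state is a bounded analytic function of $\la$ in the upper half-plane. If it has lost little of its norm at height $y$, it is close in the mean to its boundary values (Lemma \ref{lem:hardy}). Choosing $t\|w\|^2\ll y\ll1$, we find that the golden rule condition does suffice for most $\la$.

In the gas $B$ is the total potential $\sum U(x_i-x_j)$, which does not vanish on the open channel but has size $N^{-1}$ there. With $t=N^2$ and $\|w\|^2\sim N^{-3}$, the error becomes
\begin{equation}\label{eq:balance}
ty\,N^{-1}+t\|w\|^2y^{-1}\sim Ny+(Ny)^{-1},
\end{equation}
which is never small. We therefore have to estimate the coupling with no loss, not even a logarithm, and then gain a small factor. The gain comes from the three-body problem.

\section{Notation and Technical Lemmas}\label{sec:tech}

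From now on we multiply all lengths by $N$. With $T=-\sum_j\Delta_j$ and $\VV(v)=\sum_{i<j}v(x_i-x_j)$, the operator $H_N(v)$ becomes $N^2(T+\VV(v))$. We thus consider times up to $N^2t_0$ and energies of order $N^{-1}$. For a fixed $\la\in I$ we write $\Vt=\Vt_{a(\la)}$ and
\[
K=T+\VV(V_*),\quad B=\VV(U),\quad H=K-(1+\la)B,\quad\Ht=T+\VV(\Vt).
\]
These operators act on all of $L^2(\R^{3N})$. Let $R_0$ be such that $V_*$ and $\Vt$ are supported in the ball $B_{R_0}$. The scattering solution $\ft$ of $\Vt$ is smooth, with $c\leq\ft\leq1$, and we set
\[
D=\nabla-\nabla\ft/\ft=\ft\,\nabla\ft^{-1}.
\]

Pairs of particles are denoted by $p$ and triples by $q$. Their centres of mass are $X_p,X_q$ and their relative coordinates are $x_p\in\R^3$, $y_q\in\R^6$. A subscript $p$ or $q$ on a two- or three-body operator means that it acts on that relative coordinate. The kinetic energy of the particles outside $q$ is $T_q'$. Finally, $n_R$ is the number of pairs with $|x_p|\leq R$.

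The first lemma is a simple instance of the cell method of \cite{LY}.

\begin{lemma}\label{lem:count}\mbox{}\\
For every $R>0$ one has $n_R\leq C_RK$. In particular, $\Ht\leq CK$.
\end{lemma}

\begin{proof}
Let $e_n$ be the Neumann ground state energy of $n\geq2$ particles in a cube of side $2R$, with potential $V_*$. Then $e_2>0$, and summing over pairs gives $e_n\geq ne_2/2$. If we cut the cube into a fixed number $m$ of small cells, the Cauchy--Schwarz inequality gives $e_n\geq c(n^2/m-n)$. Together these imply $e_n\geq cn(n-1)$. By Neumann bracketing, $K$ is bounded below by $c$ times the number of pairs lying in a common cube of any grid of side $2R$. A pair at distance at most $R$ lies in a common cube for at least $1/8$ of the translates of the grid.
\end{proof}

\begin{lemma}\label{lem:free}\mbox{}\\
For non-negative functions $w$ and all $z\in\R^3$,
\begin{align}
w(x_l-z)&\leq C\|w\|_{3/2}(-\Delta_l),\label{eq:leaf}\\
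w(x_i-x_j)&\leq CN\|w\|_1(N^{-2}-\Delta_i)(N^{-2}-\Delta_j).\label{eq:edge}
\end{align}
Moreover, if $0\leq w\in L^1(\R^6)$, $m\geq0$ and $\Phi=e^{-NT}\chi$, then
\begin{equation}\label{eq:triple}
\sum_q\big\langle\Phi,w(y_q)(N^{-1}+T_q')^m\Phi\big\rangle\leq C_m\|w\|_1N^{-3-m}\|\chi\|^2.
\end{equation}
\end{lemma}

\begin{proof}
The first bound is Sobolev's inequality. For the second, fix $x_i-x_j$ and the total momentum of the pair, and use the Cauchy--Schwarz inequality in Fourier space, with $\int(N^{-2}+\xi^2)^{-2}\dd\xi=CN$.

For \eqref{eq:triple}, fix $y_q$. The Fourier transform of $\Phi$ in the other variables is, up to a phase in the integrand and a constant, the integral of $\hat\Phi$ over the momenta of $q$ with prescribed sum. Split this integral according to the order $|\xi_i|\leq|\xi_j|\leq|\xi_k|$ of the three momenta, and use $\xi_i,\xi_j$ as variables. Apply the Cauchy--Schwarz inequality with the weight
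\[
\omega_{ijk}=\frac{\xi_i^2\xi_j^2}{\nu(|\xi_j|)},\qquad\nu(r)=1+\#\{l\notin q:|\xi_l|\geq r\}.
\]
Regarding $T$ and $T_q'$ as functions of the momenta, the square of the integral is at most
\[
\Big(\int\omega_{ijk}^{-1}\,e^{-N(\xi_j^2+T_q')}\Big)\Big(\int\omega_{ijk}\,e^{-NT}|\hat\chi|^2\Big).
\]
The first factor is bounded by
\[
16\pi^2e^{-NT_q'}\int_0^\infty r\nu(r)e^{-Nr^2}\dd r\leq8\pi^2(N^{-1}+T_q')e^{-NT_q'}\leq CN^{-1}.
\]
For given $i,j$, the number of admissible indices $k$ equals $\nu(|\xi_j|)$. Therefore the sum of $\omega_{ijk}$ over all admissible $(i,j,k)$ is at most $\sum_{i,j}\xi_i^2\xi_j^2=T^2$. Since $(N^{-1}+T)^mT^2e^{-NT}\leq C_mN^{-2-m}$ and the bounds are uniform in $y_q$, the claim follows.
\end{proof}

We quote two known results. The first is invariant under dilations, and we state it in our units.

\begin{lemma}[{\cite[Prop.~3.1]{ESY2}}]\label{lem:esy}\mbox{}\\
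If $\varrho$ in \eqref{eq:rho} is small enough, every symmetric $\Psi\in H^2(\R^{3N})$ satisfies
\[
N(N-1)\big\|\nabla_1\nabla_2\big(\Psi/\ft(x_1-x_2)\big)\big\|^2\leq C\|\Ht\Psi\|^2.
\]
\end{lemma}

The heat kernels of $h_2(\Vt)$ and $h_3(\Vt)$ lie between zero and the free ones, so the next bound applies to them.

\begin{lemma}[{\cite{D}, \cite[Ch.~6]{O}}]\label{lem:davies}\mbox{}\\
Let $h\geq0$ be self-adjoint on $L^2(\R^d)$, with $|e^{-sh}(x,y)|\leq Cs^{-d/2}e^{-c|x-y|^2/s}$ for all $s>0$. Then the kernel of $s\,he^{-sh}$ obeys the same bound, with other constants.
\end{lemma}

Let $G_s$ be the kernel of $e^{2s\Delta}$ on $\R^3$.

\begin{lemma}\label{lem:heat}\mbox{}\\
If $\zeta\in L^2+L^\infty$ is even, $|x|\leq R_0$ and $s>0$, then
\[
\big|De^{-sh_2(\Vt)}\zeta(x)\big|\leq k(s)\,(G_{Cs}*|\zeta|)(x),\qquad k(s):=C\min\{s^{-1/2},s^{-1}\}.
\]
\end{lemma}

\begin{proof}
Put $w(s)=e^{-sh_2(\Vt)}\zeta$, so that $|w(s)|\leq G_s*|\zeta|$. For $s\leq1$ it suffices to differentiate Duhamel's formula, using $|\nabla G_\sigma|\leq C\sigma^{-1/2}G_{2\sigma}$.

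Let $s\geq1$ and $M=(G_{C_1s}*|\zeta|)(0)$, with $C_1$ large. On $B_{R_0}$, at times between $s/2$ and $s$, we have $|w|\leq CM$ and, by Lemma \ref{lem:davies}, $|\partial_sw|\leq CM/s$. Write
\[
w(s)=G_{s/2}*w(s/2)-\int_0^{s/2}G_\sigma*\big(\Vt w(s-\sigma)\big)\dd\sigma.
\]
On $B_{R_0}$ the first term has second derivatives $\mathcal O(M/s)$. It is even, so its gradient is also $\mathcal O(M/s)$. In the second term we replace $w(s-\sigma)$ by $w(s)$ and then extend the integral to $(0,\infty)$. Since
\[
\|\nabla G_\sigma\|_{L^1(B_{2R_0})}\leq C\min\{\sigma^{-1/2},\sigma^{-5/2}\},
\]
both steps change the gradient by $\mathcal O(M/s)$. With $\Gamma=(-2\Delta)^{-1}$ we obtain, on $B_{R_0}$,
\[
(1+\Gamma\Vt)w(s)=b+e,\qquad b\in\mathbb C,\quad\|e\|_{C^1(B_{R_0})}\leq CM/s.
\]
Also $(1+\Gamma\Vt)\ft=1$. The operator $\Gamma\Vt$ has norm at most $\varrho/2$ on bounded functions and maps them into $C^1$. Hence $\|w(s)-b\ft\|_{C^1(B_{R_0})}\leq CM/s$, and the claim follows from $D\ft=0$.
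\end{proof}

The last two lemmas are the general form of the argument of Section \ref{sec:toy}.

\begin{lemma}[Damping]\label{lem:damp}\mbox{}\\
Let $H$ be self-adjoint, $B\geq0$ bounded and $y>0$. If $\Phi(t)$ is a strong solution of $(H-iyB-i\partial_t)\Phi=B^{1/2}g_1+g_2$, with $g_1,g_2$ continuous, then
\[
\big\|e^{-it(H-iyB)}\Phi(0)-\Phi(t)\big\|\leq\Big(\frac1{2y}\int_0^t\|g_1\|^2\Big)^{1/2}+\int_0^t\|g_2\|.
\]
\end{lemma}

\begin{proof}
By linearity the two sources can be treated separately. For $g_2$ use Duhamel's formula. The response $d$ to $g_1$ satisfies
\[
\partial_t\|d\|^2\leq-2y\|B^{1/2}d\|^2+2\|g_1\|\|B^{1/2}d\|\leq\|g_1\|^2/(2y).\qedhere
\]
\end{proof}

\begin{lemma}[Removal of the damping]\label{lem:hardy}\mbox{}\\
Let $u$ take values in the unit ball of a Hilbert space, and be analytic in the upper half-plane and continuous on its closure. For a bounded measurable set $I\subset\R$,
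\[
\int_I\|u(\la+iy)-u(\la)\|^2\dd\la\leq\int_I\big(1-\|u(\la+iy)\|^2\big)\dd\la+o(1)
\]
as $y\downarrow0$, uniformly in $u$.
\end{lemma}

\begin{proof}
Given $\varepsilon>0$, let $m$ be an outer function in the Hardy space $H^2$ with $|m|^2=1$ on $I$ and $|m|^2=\varepsilon/(1+\la^2)$ on $\R\setminus I$. Then $v=mu$ belongs to the vector-valued Hardy space. The Paley--Wiener theorem and the inequality $(1-e^{-y\xi})^2\leq1-e^{-2y\xi}$, $\xi\geq0$, give
\[
\int_\R\|v(\la+iy)-v(\la)\|^2\dd\la\leq\int_\R\big(\|v(\la)\|^2-\|v(\la+iy)\|^2\big)\dd\la.
\]
Replacing $m(\la+iy)$ by $m(\la)$ costs at most $C\|m\|\,\|m(\cdot+iy)-m\|$, which tends to zero with $y$. The complement of $I$ contributes at most $\pi\varepsilon$ to the right side.
\end{proof}

\section{Low-Energy States}\label{sec:low}

Fix $\kappa>0$, and let $\LL$ be the space of symmetric functions in the spectral subspace $\Ht\leq\kappa/N$. In this section $\Psi\in\LL$ is normalized, and the constants may depend on $\kappa$ and $\la$. For $0\leq s\leq N$ the vector $\Psi^{(s)}=e^{s\Ht}\Psi$ lies in $\LL$ and has norm at most $e^\kappa$. Since $\Vt\geq0$, the Feynman--Kac formula gives the pointwise bound
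\begin{equation}\label{eq:dom}
|\Psi|\leq e^{-NT}|\Psi^{(N)}|.
\end{equation}

Join two particles by an edge if their distance is at most $R$. We call a configuration \emph{$R$-crowded} if this graph contains four disjoint edges, or if it has two adjacent edges and at least four non-isolated vertices. In the remaining configurations, the graph consists either of at most three disjoint edges or of one connected triple.

\begin{proposition}[Clusters are rare]\label{pro:rare}\mbox{}\\
Let $R>0$, let $m\geq1$ be an integer and put $\mathcal E=|\Psi|^2+|\nabla\Psi|^2$. Then
\begin{gather}
\int n_R^m|\Psi|^2\leq CN^{-1},\qquad\sum_q\int_{|y_q|\leq R}\mathcal E\leq CN^{-3},\label{eq:r1}\\
\int_{R\text{-crowded}}n_R^m\,\mathcal E\leq CN^{-4},\label{eq:r2}
\end{gather}
with $C=C_{R,m}$. Furthermore, let $j\in\{0,1,2\}$, let $w,w_b\geq0$, and let the points $z_b$ depend only on the positions of the particles in $q$. Then
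\begin{equation}\label{eq:r3}
\sum_q\sum_{l_1,\dots,l_j}\int w(y_q)\prod_{b=1}^jw_b(x_{l_b}-z_b)\,|\Psi|^2\leq CN^{-3-j}\|w\|_1\prod_{b=1}^j\|w_b\|_{3/2},
\end{equation}
where the indices $l_b$ are distinct and lie outside $q$.
\end{proposition}

\begin{proof}
By \eqref{eq:dom}, in the integrals without gradients we may replace $\Psi$ by $e^{-NT}\chi$, with $\|\chi\|\leq e^\kappa$. Then \eqref{eq:r3} follows from \eqref{eq:leaf} and \eqref{eq:triple}.

Take $0\leq\theta\in C_c^\infty$ and a finite graph $\mathcal G$ without isolated vertices. Let $\mu_{\mathcal G}$ be the sum, over all labellings of the vertices by distinct particles, of the product of $\theta(x_i-x_j)$ over the edges. To estimate $\int\mu_{\mathcal G}|\Psi|^2$, keep only a spanning forest. If $\mathcal G$ has two adjacent edges, choose the forest so that it contains two such edges. Remove leaves one at a time by \eqref{eq:leaf}, until the tree containing these two edges is reduced to them and every other tree to a single edge. Apply \eqref{eq:edge} to the single edges.

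After summation over the labels, each removed leaf gives a kinetic energy $S$ and each single edge gives $N(N^{-1}+S)^2$. Here $S=T_q'$ if a triple $q$ is left, and $S=T$ otherwise. By \eqref{eq:triple}, or by the spectral theorem, each of these factors costs $CN^{-1}$, and the triple costs $CN^{-3}$. So the integral is $\mathcal O(N^{-1})$ in all cases, $\mathcal O(N^{-3})$ if $\mathcal G$ has adjacent edges, and $\mathcal O(N^{-4})$ if $\mathcal G$ is crowded.

The same bounds hold for $\nabla\Psi$. Indeed, $\Vt\geq0$ implies
\[
\int\mu_{\mathcal G}|\nabla\Psi|^2\leq\int\mu_{\mathcal G}|\Psi||\Ht\Psi|+\frac12\int|\Delta\mu_{\mathcal G}||\Psi|^2,
\]
where $\Ht\Psi\in\LL$ and $|\Delta\mu_{\mathcal G}|$ is bounded by a function of the same type with a larger $\theta$. Finally, each weight in \eqref{eq:r1} and \eqref{eq:r2} is bounded by a finite combination of functions $\mu_{\mathcal G}$ of the appropriate kind.
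\end{proof}

Let $\alpha$ be a pair or a triple. We write $\Ht=h_\alpha+A_\alpha+W_\alpha$. Here $h_\alpha$ is $h_2(\Vt)$ or $h_3(\Vt)$ in the relative coordinate, and $W_\alpha\geq0$ is the interaction of $\alpha$ with the other particles. The operator $A_\alpha\geq0$ describes the centre of mass and the other particles, and commutes with $h_\alpha$. Duhamel's formula reads
\begin{equation}\label{eq:duh}
\Psi=e^{-s(h_\alpha+A_\alpha)}\Psi^{(s)}-\int_0^se^{-\sigma(h_\alpha+A_\alpha)}W_\alpha\Psi^{(\sigma)}\dd\sigma,\qquad0\leq s\leq N.
\end{equation}

For $R\geq2R_0$, let $\one_{p,R}$ be the indicator of the set where $|x_p|\leq R_0$ and no other particle is within distance $R$ of a member of $p$. On this set $\Psi$ is almost proportional to $\ft(x_p)$.

\begin{proposition}[Isolated pairs]\label{pro:pair}\mbox{}\\
There is a function $\varepsilon(R)$, tending to zero as $R\to\infty$, such that
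\[
\Big(\sum_p\|\one_{p,R}D_p\Psi\|^2\Big)^{1/2}\leq\varepsilon(R)N^{-3/2}+CN^{-7/4}.
\]
\end{proposition}

\begin{proof}
We use \eqref{eq:duh} with $\alpha=p$ and $s=N$. All the functions in it are even in $x_p$.

Consider the first term, for $p=\{1,2\}$. The contraction $e^{-NA_p}$ can be dropped. Write $\Psi^{(N)}=\ft(x_p)\phi$ and fix the variables other than $x_p$. As $\ft$ is invariant under the semigroup and $D\ft=0$, we may subtract any constant from $\phi$. Lemma \ref{lem:heat} and the Gaussian Poincar\'e inequality give
\[
\big\|\one_{|x_p|\leq R_0}D_pe^{-Nh_p}\Psi^{(N)}\big\|^2\leq CN^{-1}\int G_{CN}(x_p)\big(|\nabla_1\phi|^2+|\nabla_2\phi|^2\big).
\]
Apply \eqref{eq:leaf} in $x_2$ to the first summand and in $x_1$ to the second. Since $\|G_{CN}\|_{3/2}\leq CN^{-1/2}$, the right side is at most $CN^{-3/2}\|\nabla_1\nabla_2\phi\|^2$, which is $\mathcal O(N^{-11/2})$ by Lemma \ref{lem:esy}. The sum over $p$ is $\mathcal O(N^{-7/2})$.

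For the second term, put $u=|\Psi^{(\sigma)}|$. Let $\mathcal P$ be the product of the convolution with $G_{C\sigma}$ in $x_p$ and of the free heat semigroup at time $\sigma$ in the other variables. It is a symmetric Markov operator. By Lemma \ref{lem:heat} and the Feynman--Kac formula, for $|x_p|\leq R_0$,
\[
\big|D_pe^{-\sigma(h_p+A_p)}W_p\Psi^{(\sigma)}\big|^2\leq k(\sigma)^2\big(\mathcal P(W_pu)\big)^2\leq k(\sigma)^2\,\mathcal P(W_p)\,\mathcal P(W_pu^2).
\]
Set $\gamma(z)=(1+\sigma)^{-3/2}e^{-c|z|^2/(1+\sigma)}$, with $c$ small, and $\gamma^R=\gamma\one_{|z|\geq R/2}$. Then
\[
\one_{p,R}\,\mathcal P(W_p)\leq C\one_{|x_p|\leq R_0}\sum_{j\notin p}\gamma^R(x_j-X_p).
\]
Applying $\mathcal P$ to the right side gives at most $C\gamma(x_p)\sum_j\beta(x_j-X_p)$, where $\beta$ is a Gaussian average of $\gamma^R$. In particular $\|\beta\|_{3/2}\leq C$ and
\[
\|\beta\|_\infty\leq b(\sigma,R):=(1+\sigma)^{-3/2}e^{-cR^2/(4+4\sigma)}.
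\]
By the symmetry of $\mathcal P$, we are left with
\[
\sum_p\sum_{i\in p}\sum_{l,j\notin p}\int\gamma(x_p)\,\Vt(x_i-x_l)\,\beta(x_j-X_p)\,u^2.
\]
Apply \eqref{eq:r3} to the triple $p\cup\{l\}$, noting that $\|\gamma\|_1\leq C$. The terms with $j=l$ give $Cb(\sigma,R)N^{-3}$ and the others give $CN^{-4}$. By Minkowski's inequality, the second term of \eqref{eq:duh} contributes at most
\[
CN^{-3/2}\int_0^\infty k(\sigma)\,b(\sigma,R)^{1/2}\dd\sigma+CN^{-2}\log N.
\]
The integral tends to zero as $R\to\infty$, by dominated convergence.
\end{proof}

For a function $e$ on $\R^6$, let $[e]_q\Psi=\int e(y_q)\Psi\dd y_q$. This is a function of $X_q$ and of the particles outside $q$. The next statement says that near a triple collision $\Psi$ solves the zero-energy three-body equation, up to an error smaller than its own size $N^{-3/2}$.

\begin{proposition}[Triples]\label{pro:triple}\mbox{}\\
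If $e\in C_c^\infty(\R^6)$, then $\sum_q\big\|[h_3(\Vt)e]_q\Psi\big\|^2\leq C_eN^{-7/2}$.
\end{proposition}

\begin{proof}
Put $e_\sigma=e^{-\sigma h_3(\Vt)}h_3(\Vt)e$. By Lemma \ref{lem:davies}, $\|e_\sigma\|_1\leq C_e/(1+\sigma)$. Formula \eqref{eq:duh} gives
\[
[e_0]_q\Psi=e^{-sA_q}[e_s]_q\Psi^{(s)}-\int_0^se^{-\sigma A_q}[e_\sigma]_q\big(W_q\Psi^{(\sigma)}\big)\dd\sigma.
\]
We use $\|[e_\sigma]_q\Phi\|^2\leq C\|e_\sigma\|_1\int|e_\sigma(y_q)||\Phi|^2$ and then \eqref{eq:r3}, with $j=0$ in the first term and $j=1,2$ in the expansion of $W_q^2$. The $\ell^2$ norm over $q$ is at most $C_e(s^{-1}N^{-3/2}+sN^{-2})$. Take $s=N^{1/4}$.
\end{proof}

\section{Metastability}\label{sec:meta}

We begin with the critical values. For $n=2,3$, let $\mathfrak k$ be the quadratic form of $h_n(V_*)$. By Hardy's inequality it is an equivalent scalar product on $\dot H^1$. The form of the potential $U$ (summed over the three pairs if $n=3$) is represented in this scalar product by a bounded operator $\mathcal K\geq0$. The equation $h_n(V_\la)\psi=0$ becomes
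\begin{equation}\label{eq:BS}
\psi=(1+\la)\mathcal K\psi,
\end{equation}
which is the counterpart of the homogeneous equation in \cite[Sect.~6]{CCFT}.

\begin{proof}[Proof of Proposition \ref{pro:crit}]
A self-adjoint operator on a separable space has at most countably many eigenvalues, and this proves (ii).

Let $n=2$ and restrict to radial functions. Then $\mathcal K$ is compact and of infinite rank. Its positive eigenvalues $(1+\la_j)^{-1}$ are simple, by uniqueness for the radial equation. Let $\psi_j$ be the eigenfunctions. For $\la>\la_j$ the form of $h_2(V_\la)$ is negative on the span of $\psi_0,\dots,\psi_j$, whence the bound states.

Let $f_*$ and $a_*$ be the scattering solution and the scattering length of $V_*$, and define $b$ by $\mathfrak k(b,\psi)=\int Uf_*\psi$. Then $f=f_*+(1+\la)(1-(1+\la)\mathcal K)^{-1}b$, and Green's formula yields
\[
8\pi a(\la)=8\pi a_*-(1+\la)\int Uf_*^2-(1+\la)^2\,\mathfrak k\big(b,(1-(1+\la)\mathcal K)^{-1}b\big).
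\]
For large $|x|$ we have $\psi_j=\beta_j/|x|$, with $\beta_j\neq0$, and Green's formula gives $(1+\la_j)\mathfrak k(b,\psi_j)=8\pi\beta_j$. Hence $\la_j$ is a simple pole with positive residue.
\end{proof}

We now embed the repulsive gas in the true one. The error is measured in the norm
\[
\|r\|_-=\sup\big\{|\langle\zeta,r\rangle|:\ \zeta\in H^1,\ \langle\zeta,K\zeta\rangle\leq1\big\}.
\]
By Lemma \ref{lem:count},
\begin{equation}\label{eq:minus}
\|r\|_-\leq C_R\|r\|\qquad\text{if $r$ is supported in }\{n_R\geq1\}.
\end{equation}

\begin{proposition}[Open channel]\label{pro:J}\mbox{}\\
Let $\la\in I$ not be three-body critical, and let $\kappa>0$. There is a constant $C$ with the following property. For every $\eta>0$ and all large $N$ there is a bounded linear map $J:\LL\to H^2(\R^{3N})$ such that, for all normalized $\Psi\in\LL$,
\begin{align}
\|J\Psi-\Psi\|^2+\|B^{1/2}J\Psi\|^2&\leq CN^{-1},\label{eq:J1}\\
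\|(HJ-J\Ht)\Psi\|_-^2&\leq\eta N^{-3}.\label{eq:J2}
\end{align}
\end{proposition}

\begin{proof}
We take $J=F+J_3$, where $F$ is a Jastrow factor and $J_3$ acts on triples.

\emph{Step 1: pairs.} Let $g=f/\ft\in W^{2,\infty}$, where $f$ is the scattering solution of $V_\la$. The two scattering lengths agree, so $g=1$ outside $B_{R_0}$. The scattering equations imply
\begin{equation}\label{eq:g}
-2\Delta g+(V_\la-\Vt)g=4\nabla g\cdot\nabla\ft/\ft.
\end{equation}
Choose a radial $\vartheta\in C_c^\infty(B_{2R_0})$ with $0\leq\vartheta\leq1$ and $\vartheta=1$ on $B_{R_0}$. Choose a smooth $\Theta$ equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Define
\[
F=\Theta\Big(\sum_p\vartheta(x_p)\Big)\prod_pg(x_p).
\]
On the support of $F$ at most four factors $g$ differ from $1$. Hence $|F|\leq C$, and $F=1$ where $n_{2R_0}=0$. By \eqref{eq:r1}, $F$ satisfies \eqref{eq:J1}. The function
\[
r_F:=(HF-F\Ht)\Psi=-2\nabla F\cdot\nabla\Psi+\big(\VV(V_\la-\Vt)F-\Delta F\big)\Psi
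\]
obeys $|r_F|\leq Cn_{2R_0}^2(|\Psi|+|\nabla\Psi|)$.

Let $R\geq2R_0$ and consider the graph at distance $R$. If it consists of at most three disjoint edges, then \eqref{eq:g} gives
\[
r_F=-4\sum_p\Big(\prod_{p'\neq p}g(x_{p'})\Big)\nabla g(x_p)\cdot D_p\Psi.
\]
This part of $r_F$ is supported in $\{n_{R_0}\geq1\}$, and its square is at most $C\sum_p\one_{p,R}|D_p\Psi|^2$, with $C$ independent of $R$.

If the graph is one connected triple $q$, then $r_F=S_q\Psi$. Here $S$ is the operator $h_3(V_\la)g_3-g_3h_3(\Vt)$, with $g_3=\prod_{i<j}g(y_i-y_j)$, multiplied by the indicator of the set where the triple is connected. It is a differential operator of first order on $\R^6$, with bounded coefficients supported in $B_{2R}$.

On crowded configurations both $r_F$ and $\sum_qS_q\Psi$ are controlled by \eqref{eq:r2}. With \eqref{eq:minus} and Proposition \ref{pro:pair} we conclude that
\begin{equation}\label{eq:step1}
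\Big\|r_F-\sum_qS_q\Psi\Big\|_-\leq C\varepsilon(R)N^{-3/2}+C_RN^{-7/4}.
\end{equation}
We fix $R$ so that $C\varepsilon(R)\leq\sqrt\eta/3$.

\emph{Step 2: the three-body problem.} Equip $\dot H^1(\R^6)$ with the scalar product $\mathfrak k$. Since $\la$ is not three-body critical, no non-zero element of this space annihilates $h_3(V_\la)C_c^\infty$. Therefore $h_3(V_\la)C_c^\infty$ is dense in the dual space $(\dot H^1)^*$.

By Rellich's theorem, $S$ is compact from $H^1(B_{2R})$ to $(\dot H^1)^*$. Moreover, the functionals $[e]\psi=\int e\psi$, with $e\in C_c^\infty(B_{2R})$, are dense in $H^1(B_{2R})^*$. So, given $\eta'>0$, there are finitely many $u_k\in C_c^\infty(\R^6)$ and $e_k\in C_c^\infty(B_{2R})$ such that
\[
E:=S+\sum_k\big(h_3(V_\la)u_k\big)\,[e_k]
\]
has norm at most $\eta'$ between these two spaces.

Let $\mathfrak k_\ell$ be the form $\mathfrak k$ with the integration restricted to $B_\ell$. We claim that, for large $\ell$ and all $\zeta\in H^1(B_\ell)$,
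\begin{equation}\label{eq:local}
|\langle\zeta,E\psi\rangle|\leq2\eta'\,\mathfrak k_\ell[\zeta]^{1/2}\|\psi\|_{H^1(B_{2R})}.
\end{equation}
Otherwise there are $\ell_n\to\infty$, functions $\zeta_n$ with $\mathfrak k_{\ell_n}[\zeta_n]=1$, and unit vectors $\psi_n$, with $|\langle\zeta_n,E\psi_n\rangle|>2\eta'$. As $V_*\geq c$ near the origin, $\zeta_n$ is bounded in $H^1_{\rm loc}$. A subsequence converges in $L^2_{\rm loc}$ to some $\zeta$ with $\mathfrak k[\zeta]\leq1$. This $\zeta$ is a constant plus an element of $\dot H^1$. The constant vanishes, because $V_*(y_1-y_2)$ is not integrable on $\R^6$. The functions $E\psi_n$ are bounded in $L^2$ and supported in a fixed ball, so $\limsup|\langle\zeta_n,E\psi_n\rangle|\leq\eta'$, a contradiction. We fix $\ell\geq2R$ such that \eqref{eq:local} holds and $B_\ell$ contains the supports of the $u_k$.

\emph{Step 3: triples in the gas.} Set $J_3\Psi=\sum_{q,k}u_k(y_q)\,[e_k]_q\Psi$. The kinetic energies of $X_q$ and of the particles outside $q$ commute with each summand. Hence
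\[
\sum_qS_q\Psi+(HJ_3-J_3\Ht)\Psi=\sum_q\big(E_q\Psi+r_q'+r_q''\big),
\]
where
\begin{align*}
r_q'&=-\sum_ku_k(y_q)\,[h_3(\Vt)e_k]_q\Psi,\\
r_q''&=\sum_ku_k(y_q)\Big(Z_q\,[e_k]_q\Psi-[e_k]_q\big(\widetilde Z_q\Psi\big)\Big).
\end{align*}
Here $Z_q$ and $\widetilde Z_q$ are the sums of $V_\la$ and of $\Vt$ over the pairs not contained in $q$.

Let $\nu_q$ be the number of particles outside $q$ within distance $10\ell$ of $X_q$, plus the number of pairs disjoint from $q$ at distance at most $2\ell$. It does not depend on $y_q$. Call $q$ \emph{small} if $|y_q|\leq\ell$. If $q$ is small, then:
\begin{itemize}
\item $|Z_q|+\widetilde Z_q\leq C\nu_q$ and $B\leq C(1+\nu_q)$;
\item there are at most $C(1+\nu_q)^3$ small triples, and $q$ is the only one if $\nu_q=0$;
\item $\nu_q\leq n_{11\ell}$, and the configuration is $11\ell$-crowded if $\nu_q\geq1$.
\end{itemize}
The second property shows that functions $\phi_q$ supported where $q$ is small satisfy
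\begin{equation}\label{eq:sum}
\Big\|\sum_q\phi_q\Big\|^2\leq C\sum_q\big\|(1+\nu_q)^{3/2}\phi_q\big\|^2.
\end{equation}
The third property and \eqref{eq:r2} give, for every $m\geq1$,
\begin{equation}\label{eq:nu}
\sum_q\int_{|y_q|\leq\ell}\nu_q^m\big(|\Psi|^2+|\nabla\Psi|^2\big)\leq CN^{-4}.
\end{equation}

In the rest of the proof, $C'$ denotes constants which may depend on $R$, $\ell$, $u_k$ and $e_k$. By \eqref{eq:sum}, \eqref{eq:nu} and Proposition \ref{pro:triple},
\[
\Big\|\sum_q\big(\one_{\nu_q\geq1}E_q\Psi+r_q'+r_q''\big)\Big\|\leq C'N^{-7/4}.
\]
The same bound holds in the norm $\|\cdot\|_-$, by \eqref{eq:minus}.

For the remaining term, apply \eqref{eq:local} in the variable $y_q$, at fixed values of the others. At most one triple is small with $\nu_q=0$. So the forms $\mathfrak k_\ell[\zeta]$, integrated over $\{\nu_q=0\}$ and summed over $q$, add up to at most $\langle\zeta,K\zeta\rangle$. The Cauchy--Schwarz inequality and \eqref{eq:r1} give
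\[
\Big\|\sum_q\one_{\nu_q=0}E_q\Psi\Big\|_-\leq\eta'C_RN^{-3/2},
\]
where $C_R$ depends neither on $\eta'$ nor on $\ell$. Choose $\eta'$ with $\eta'C_R\leq\sqrt\eta/3$. Together with \eqref{eq:step1}, this proves \eqref{eq:J2} for large $N$.

Finally, \eqref{eq:sum}, \eqref{eq:nu} and \eqref{eq:r1} give $\|(1+B)^{1/2}J_3\Psi\|^2\leq C'N^{-3}$. Hence \eqref{eq:J1} holds for large $N$, with a constant independent of $\eta$.
\end{proof}

It remains to eliminate the error \eqref{eq:J2}. We do so with the resolvent of $K$, the member of the family for which the molecular channel is closed.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Part (i).} By Assumption \ref{as:data} and Lemma \ref{lem:count}, $\langle\Psi_N,\Ht\Psi_N\rangle\leq C/N$. The component of $\Psi_N$ orthogonal to $\LL$ thus has norm at most $C\kappa^{-1/2}$. Both evolutions are contractions and $\kappa$ is arbitrary, so it suffices to treat normalized $\Psi\in\LL$, uniformly.

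Let $\Psi(t)=e^{-it\Ht}\Psi$, $y=\delta/N$ with $0<\delta\leq1$, and $z=\la+iy$. Put $H_z=H-iyB=K-(1+z)B$. With $J$ as in Proposition \ref{pro:J}, define
\[
u(t)=(K+N^{-1})^{-1}(HJ-J\Ht)\Psi(t),\qquad\Phi(t)=J\Psi(t)-u(t).
\]
By \eqref{eq:J2}, $\langle u,(K+N^{-1})u\rangle\leq\eta N^{-3}$. Since $B\leq K$, and $\partial_t\Psi(t)\in\LL$ has norm at most $\kappa/N$, we get
\[
\|B^{1/2}u\|^2\leq\eta N^{-3},\qquad\|u\|\leq\sqrt\eta\,N^{-1},\qquad\|\partial_tu\|\leq\kappa\sqrt\eta\,N^{-2}.
\]
In particular $\|\Phi(t)-\Psi(t)\|\to0$, uniformly in $t$. A direct computation gives $(H_z-i\partial_t)\Phi=B^{1/2}g_1+g_2$, with
\[
g_1=-iyB^{1/2}J\Psi(t)+(1+z)B^{1/2}u,\qquad g_2=N^{-1}u+i\partial_tu.
\]
Hence $\|g_1\|^2\leq C(\delta^2+\eta)N^{-3}$ and $\|g_2\|\leq C\sqrt\eta\,N^{-2}$, with $C$ independent of $\delta$ and $\eta$. Lemma \ref{lem:damp} yields
\[
\limsup_{N\to\infty}\sup_{0\leq t\leq N^2t_0}\big\|e^{-itH_z}\Psi-\Psi(t)\big\|\leq C\sqrt{t_0(\delta+\eta/\delta)}+Ct_0\sqrt\eta.
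\]
This is \eqref{eq:balance}, with the additional factor $\eta$. The left side does not depend on $\eta$. We let $\eta\to0$ and then $\delta\to0$.

\emph{Part (ii).} We return to the units of Section \ref{sec:main}. For $t\geq0$ the function $z\mapsto u_{N,t}(z)=e^{-itH_N(V_z)}\Psi_N$ is entire. Its norm is at most one in the upper half-plane, because $U\geq0$. Let $d_N(\la,\delta)\leq2$ be the supremum appearing in part (i). Then
\[
1-\|u_{N,t}(\la+i\delta/N)\|^2\leq2d_N(\la,\delta).
\]
By Lemma \ref{lem:hardy} and the triangle inequality, the integral in (ii) is at most
\[
C\int_Id_N(\la,\delta)\dd\la+o(1)
\]
as $N\to\infty$, uniformly in $t\in[0,t_0]$. By Proposition \ref{pro:crit}, part (i) applies to almost every $\la\in I$. Fatou's lemma, used first for $N\to\infty$ and then for $\delta\to0$, concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gp}]
The main theorem of \cite{ESY1} contains the following statement. Let $v\geq0$ be bounded, radial and compactly supported, with scattering length $a$. Suppose that $\langle\Psi_N,H_N(v)\Psi_N\rangle\leq CN$ and that the one-particle density matrix of $\Psi_N$ converges to $|\varphi\rangle\langle\varphi|$, with $\varphi\in H^1$. Then, for all $k$ and $t$, the $k$-particle density matrix of $e^{-itH_N(v)}\Psi_N$ converges in trace norm to $|\varphi_t\rangle\langle\varphi_t|^{\otimes k}$, where $\varphi_t$ solves the GP equation with coupling $8\pi a$.

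By Lemma \ref{lem:count} this applies to $v=\Vt_{a(\la)}$ for each $\la\in I$. By dominated convergence it also holds in $L^1(I)$. The trace distance between the density matrices of two unit vectors is at most twice their distance in norm, so Theorem \ref{thm:main}(ii) gives the claim.
\end{proof}

\end{document}
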